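# Morse index bounds below the Teichmüller dimension, and a sublinear area bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ejiri–Micallef and Lima bound the Morse index of a closed or free boundary minimal surface by the dimension $6g-6+3m$ of its Teichmüller space plus a multiple of its area. We show that, up to an error term, one can subtract the mass that the harmonic one-forms carry away from the boundary. For closed surfaces this lowers $6g$ to $4g$, in every compact manifold and every codimension. For embedded surfaces in the settings of Fraser–Li and Choi–Wang, we prove that area grows sublinearly with topology. Lima's bound $C(M)(g+m)$ for convex three-manifolds then becomes $6g+3m+o(g+m)$.

## 1. Results

Throughout, $M$ is a compact Riemannian manifold of dimension at least 3, possibly with boundary. The surface $\Sigma$ is compact, connected and oriented, with genus $g$ and $m\ge0$ boundary components. The map $u:\Sigma\to M$ is a minimal immersion meeting $\partial M$ orthogonally along $\partial\Sigma$. We write

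- $A$ for the area, $\mathrm{II}$ for the second fundamental form, and $b$ for the first Betti number;
- $\iota$ for the index plus the nullity of the second variation $Q$ of area;
- $\upsilon$ for the dimension of the Teichmüller space of $\Sigma$.

Thus $\upsilon=6g-6+3m$, except that it is $0$ for the sphere and disc, $1$ for the annulus and $2$ for the torus. Always $b\le\upsilon\le3b$. Constants $C,c>0$ depend only on $M$ unless indicated.

### Previously known results

Ejiri and Micallef [EM] for $m=0$, and Lima [Li, Theorems 1 and 2] for $m\ge1$, proved
$$\operatorname{ind}\Sigma\le \upsilon+CA. \tag{1}$$
Their method has since been extended to constant mean curvature and capillary surfaces [SS, Se] and to the equivariant setting [KS]. To my knowledge, the term $\upsilon$ has not been lowered for general $M$. For targets of nonpositive Hermitian sectional curvature, plurisubharmonicity of the energy leads to the index bound $3g-3$ [To, Sl].

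Now let $\Sigma$ be embedded in a three-manifold with $\mathrm{Ric}\ge0$ and strictly convex boundary. Fraser and Li [FL] proved $A\le C(g+m)$, and Lima deduced [Li, Theorem 4]
$$\operatorname{ind}\Sigma\le C(g+m). \tag{2}$$
Using Kokarev's Steklov inequality [Ko] in the same argument gives $C(g+1)+3m$. The coefficient of $g$ still depends on $M$. For genus zero in the unit ball, Platt, Schulz and Wood [PSW] proved $\iota\le3m$ for $m\ge3$, with equality in examples with $m=3$ and $m=61$.

For closed embedded surfaces in three-manifolds with $\mathrm{Ric}>0$, the Choi–Wang bound [CW] is $A\le C(g+1)$. Caniato [Ca] obtained $g/8\le\operatorname{ind}\Sigma\le C(g+1)$.

### New results

Let $\eta$ be the outward conormal of $\partial\Sigma$. Let $\omega_1,\dots,\omega_b$ be an $L^2$-orthonormal basis of the space $\mathcal H$ of closed and coclosed one-forms with $\omega(\eta)=0$. The *canonical measure*
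$$\beta(B)=\sum_{k=1}^b\int_B|\omega_k|^2$$
is conformally invariant and has total mass $b$. Put $\rho=\operatorname{dist}(u,\partial M)$ and $\Sigma_r=\{\rho\ge r\}$.

**Theorem 1** (immersions, any codimension).

(i) *If $m=0$, then*
$$\iota\le 4g+CA\log(2+g/A).$$
*In particular, $\iota\le(4+\varepsilon)g+C(M,\varepsilon)A$ for every $\varepsilon>0$.*

(ii) *If $m\ge1$, then for all $\varepsilon,r\in(0,1]$,*
$$\iota\le \upsilon-\big(\beta(\Sigma_r)-\varepsilon\upsilon\big)_+ + C(M,\varepsilon)\,\frac Ar\log\frac2r .$$

(iii) *If in (ii) we also have $|\mathrm{II}|\le1/r$ on $\{\rho\le2r\}$, then*
$$\iota\le(1+\varepsilon)(4g+2m)+C(M,\varepsilon,r)A .$$

Taking $\varepsilon=r=1$ in (ii) recovers (1).

**Theorem 2** (embeddings). *Let $M$ be an orientable three-manifold and let $\Sigma$ be properly embedded.*

(i) *Suppose $\mathrm{Ric}\ge0$, $\partial M$ is strictly convex and $m\ge1$. Put $\tau=g+m+1$. Then*
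$$A\le C\frac{\tau}{\log\tau},\qquad \iota\le 6g+3m+C\frac{\tau}{\log\tau}.$$

(ii) *Suppose $M$ is closed, $\mathrm{Ric}>0$ and $g\ge3$. Then*
$$A\le C\frac g{\log g},\qquad \iota\le4g+C\,\frac{g\log\log g}{\log g}.$$

So the ambient metric enters (2) only through a lower-order term, and the linear area bounds above do not have the optimal order of growth in the genus.

I do not claim that the new bounds are optimal. The Lawson surfaces $\xi_{g,1}$ have index $2g+3$ [KW], so the best genus coefficient for closed surfaces lies in $[2,4]$. Theorem 1(ii) gives no gain from the part of $\beta$ that concentrates at $\partial M$.

### Origin of the ideas

Theorem 1 starts from the area–energy comparison of [EM, Li]. Those papers discard every Teichmüller direction. We instead compute a trace over these directions, which shows that many of them are stable. Pairing a direction with its rotation by the complex structure is the idea behind plurisubharmonicity [To]. Using a trace makes the argument tolerate curvature errors.

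Theorem 2 quantifies the familiar principle that the gap between nearby sheets forces stability. The two-point computation is in the spirit of Frankel's theorem and of Neel's coupling [Ne].

## 2. Preliminaries

Embed $M$ isometrically in $\mathbb R^D$, with standard basis $e_i$. Then $H=\Delta u$ satisfies $|H|\le C$. Unmarked norms and inner products of fields are those of $L^2(\Sigma)$. Set
$$\Phi(k)=A\log(2+k/A).$$
For every $\delta>0$ we have $\Phi(k)\le\delta k+C(\delta)A$.

### 2.1 Spectral estimates

These follow the heat kernel method used in [CT, EM, Li]. Extend the outward unit normal of $\partial M$ to a vector field $Y$ on $M$. Since $Y=\eta$ on $\partial\Sigma$, integrating $\operatorname{div}_\Sigma(|f|Y)$ gives
$$\int_{\partial\Sigma}|f|\le C\int_\Sigma(|df|+|f|). \tag{3}$$
In particular, $|\partial\Sigma|\le CA$, and for $0<\delta\le1$,
$$\int_{\partial\Sigma}f^2\le\delta\|df\|^2+C\delta^{-1}\|f\|^2. \tag{4}$$

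The Michael–Simon inequality [MS], with its boundary term, reads
$$\|f\|\le C\int_\Sigma(|df|+|H||f|)+C\int_{\partial\Sigma}|f|.$$
With (3) it gives $\|f\|\le C\int(|df|+|f|)$, and hence $A\ge c$. Applying it to $f^2$ and using Hölder's inequality gives the Nash inequality $\|f\|^2\le C\|f\|_{H^1}\|f\|_{L^1}$.

By Nash's argument, the Neumann heat kernel satisfies $p_t(x,x)\le C/t$ for $t\le1$. Let $\phi_j$ be orthonormal Neumann eigenfunctions, with eigenvalues $0=\lambda_1\le\lambda_2\le\cdots$. It follows that
$$\sum_{\lambda_j\le\lambda}\phi_j(x)^2\le C\lambda\quad(\lambda\ge1),\qquad 1+\lambda_j\ge cj/A. \tag{5}$$

**Lemma 3.**

(a) *Let $W\ge1$ be bounded and measurable. The inequality $\int W|V|^2\le\|dV\|^2$ holds on a subspace of $H^1(\Sigma;\mathbb R^D)$ of codimension at most $C\log(2+\sup W)\int W$.*

(b) *Let $L$ be a linear map of norm at most 1 from a Euclidean space with orthonormal basis $z_1,\dots,z_k$ to $H^1(\Sigma;\mathbb R^D)$. Then $\sum_j\|Lz_j\|^2\le C\Phi(k)$.*

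*Proof.* (a) It suffices to treat scalar functions. Let $\Lambda=2\sup W$. First require orthogonality to the eigenfunctions with $\lambda_j\le1$. This imposes at most $CA\le C\int W$ conditions. Write $f=f_1+f_2$, where $f_1$ has spectrum in $(1,\Lambda]$ and $f_2$ in $(\Lambda,\infty)$. Then $\int Wf_2^2\le\frac12\|df_2\|^2$.

By (5) and dyadic summation, the trace of $\int Wf_1^2$ relative to $\|df_1\|^2$ is
$$\int W\sum_{1<\lambda_j\le\Lambda}\frac{\phi_j^2}{\lambda_j}\le C\log\Lambda\int W.$$
After imposing at most twice this many conditions, we have $\int Wf_1^2\le\frac12\|df_1\|^2$. Now use $f^2\le2f_1^2+2f_2^2$.

(b) The operator $LL^*$ lies between $0$ and $1$ and has trace at most $k$. So the sum is at most the sum of the $k$ largest squared singular values of the inclusion $H^1\to L^2$. These are among the numbers $(1+\lambda_j)^{-1}$, each repeated $D$ times. By (5), the sum is at most $D\sum_{j\le k}\min(1,CA/j)\le C\Phi(k)$. ∎

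### 2.2 Area and energy

Let $\mathcal L$ be the space of $\mathbb R^D$-valued $L^2$ one-forms on $\Sigma$. Through $du$, we regard two-tensors on $\Sigma$ as elements of $\mathcal L$. Let $P$ be the pointwise orthogonal projection onto trace-free symmetric tensors.

The Hodge star $*$ acts isometrically on the form factor of $\mathcal L$. It preserves $P\mathcal L$, and for $h\in P\mathcal L$ of class $H^1$,
$$|\operatorname{div}(*h)|=|\operatorname{div}h|. \tag{6}$$
Here $\operatorname{div}$ is the intrinsic divergence. In terms of quadratic differentials, $*$ is multiplication by $\pm i$ and $\operatorname{div}$ is a multiple of $\bar\partial$.

Call a field $V$ along $u$ *admissible* if it is tangent to $M$, and tangent to $\partial M$ along $\partial\Sigma$. The comparison formula of [EM, Theorem 2.1] and [Li, §3] is
$$Q(V^\perp)=\delta^2\mathcal E(V)-2\|P\,dV\|^2 .$$
It expresses that energy minus area equals $t^2\|PdV\|^2+O(t^3)$ along a variation with velocity $V$. The energy Hessian $\delta^2\mathcal E(V)$ equals $\|dV\|^2$ plus interior and boundary terms of order zero, with coefficients bounded in terms of $M$. Hence
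$$\|dV\|^2\le Q(V^\perp)+2\|PdV\|^2+C\|V\|^2+C\int_{\partial\Sigma}|V|^2 . \tag{7}$$

Let $\mathcal X$ be the space of $H^1$ vector fields tangent to $\Sigma$ and to $\partial\Sigma$. By (7) and (4),
$$\|dX\|^2\le4\|PdX\|^2+C\|X\|^2\qquad(X\in\mathcal X). \tag{8}$$
Thus $Pd\mathcal X$ is closed. Its orthogonal complement $\mathcal T$ in $P\mathcal L$ corresponds to the holomorphic quadratic differentials that are real on $\partial\Sigma$. By Riemann–Roch, $\dim\mathcal T=\upsilon$. Let $\Theta$ be the orthogonal projection of $\mathcal L$ onto $\mathcal T$.

Take the span of the eigensections of $Q$ with nonpositive eigenvalue. To each element $\xi$ add a field $X_\xi\in\mathcal X$, depending linearly on $\xi$, such that $Pd(\xi+X_\xi)\in\mathcal T$. This produces a space $U$ of admissible fields with
$$\dim U=\iota,\qquad Q(V^\perp)\le0\ \text{ and }\ PdV\in\mathcal T\quad\text{for }V\in U. \tag{9}$$

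Finally, every closed and coclosed one-form $\omega$ satisfies
$$\sum_{i=1}^D|P(\omega\otimes e_i)|^2=|\omega|^2,\qquad \operatorname{div}P(\omega\otimes e_i)=\tfrac12H_i\,\omega. \tag{10}$$
The first sum is independent of the orthonormal basis. In an adapted basis, each of the two tangent vectors contributes $|\omega|^2/2$ and the normal vectors contribute zero. For the second identity, take the divergence of
$$2P(\omega\otimes e_i)=\omega\otimes du_i+du_i\otimes\omega-\langle\omega,du_i\rangle\,\mathrm{Id}.$$
Since $\nabla\omega$ and $\nabla du_i$ are symmetric and $\operatorname{div}\omega=0$, only $(\Delta u_i)\omega$ survives.

## 3. Closed surfaces: proof of Theorem 1(i)

Let $\Pi,\Pi',\Pi_0$ be the projections of $\mathcal L$ onto exact, coexact and harmonic forms. By (6), $*$ preserves $\mathcal T$. It also conjugates $\Pi$ to $\Pi'$. Therefore $\operatorname{tr}(\Theta\Pi)=\operatorname{tr}(\Theta\Pi')$, and
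$$2\operatorname{tr}(\Theta\Pi)=\upsilon-\operatorname{tr}(\Theta\Pi_0). \tag{11}$$

We claim that
$$\operatorname{tr}(\Theta\Pi_0)\ge2g-C\Phi(g). \tag{12}$$
By (10), $\operatorname{tr}(P\Pi_0)=2g$, so it remains to bound $\operatorname{tr}((P-\Theta)\Pi_0)$. Let $F\subset Pd\mathcal X$ be the range of $(P-\Theta)\Pi_0$. Then $\dim F\le2gD$, and for any orthonormal basis $h_l$ of $F$,
$$\operatorname{tr}((P-\Theta)\Pi_0)=\sum_l\|\Pi_0h_l\|^2 .$$

Write $h=PdX_h$ with $X_h\in\mathcal X$ linear in $h\in F$. For harmonic $\alpha=\sum_i\alpha_i\otimes e_i$, (10) gives
$$\langle\alpha,h\rangle=\langle P\alpha,dX_h\rangle=-\tfrac12\sum_i\int H_i\,\alpha_i(X_h).$$
Hence $\|\Pi_0h\|\le C\|X_h\|$.

By (8) and Lemma 3(a) with a large constant weight, $\|X_h\|_{H^1}\le C\|h\|$ on a subspace $F'\subset F$ of codimension at most $CA$. Choose the basis $h_l$ adapted to $F'$. By Lemma 3(b), the vectors in $F'$ contribute at most $C\Phi(2gD)\le C\Phi(g)$. Each remaining vector contributes at most 1. This proves (12).

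Now let $V_1,\dots,V_\iota$ be an $H^1$-orthonormal basis of $U$. By (7) and (9),
$$1\le2\|\Theta\,dV_j\|^2+C\|V_j\|^2 .$$
The map $d:U\to\mathcal L$ is a contraction with values in the range of $\Pi$. Thus
$$\sum_j\|\Theta dV_j\|^2\le\|\Theta\Pi\|_{HS}^2=\operatorname{tr}(\Theta\Pi).$$
Summing over $j$ and using (11), (12) and Lemma 3(b), we obtain
$$\iota\le\upsilon-2g+C\Phi(g)+C\Phi(\iota).$$
Since $C\Phi(\iota)\le\iota/2+C'A$, this first gives $\iota\le C(g+A)$. Consequently $\Phi(\iota)\le C\Phi(g)$. As $\upsilon-2g\le4g$, Theorem 1(i) follows. ∎

## 4. Surfaces with boundary

When $m\ge1$, the star does not preserve $\mathcal T$. We replace $\mathcal T$ by a $*$-invariant space of almost divergence-free tensors supported away from the boundary.

### Proof of Theorem 1(ii)

We may assume $\varepsilon<1/10$. Since $\beta(\Sigma_r)$ is nonincreasing in $r$, we may also assume that $r$ is below a constant depending on $M$. Then $\rho$ is smooth on $\{\rho\le r\}$, and $|\Delta\rho|\le C$ there by minimality.

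Integrating $\operatorname{div}((r-\rho)_+\nabla\rho)$ gives
$$\int_{\{\rho<r\}}|d\rho|^2\le r|\partial\Sigma|+CrA\le CrA.$$
Hence the weight
$$W=1+r^{-2}|d\rho|^2\mathbf 1_{\{\rho<r\}}$$
satisfies $\int W\le CA/r$ and $W\le2r^{-2}$.

Choose smooth functions $\chi,\zeta$ of $\rho$, with values in $[0,1]$ and $|d\chi|^2+|d\zeta|^2\le CW$, such that

- $\chi=0$ for $\rho\le r/2$ and $\chi=1$ for $\rho\ge r$;
- $\zeta=0$ for $\rho\le r/4$ and $\zeta=1$ for $\rho\ge r/2$.

Apply Lemma 3(a) to $C_1\varepsilon^{-4}W$, with $C_1=C_1(M)$ large. We get a subspace $\mathcal V\subset H^1(\Sigma;\mathbb R^D)$ of codimension
$$E\le C(M,\varepsilon)\frac Ar\log\frac2r$$
on which $\int W|V|^2\le C_1^{-1}\varepsilon^4\|dV\|^2$. By (4) and (7)–(9), we can fix $C_1$ so that
$$\int W|X|^2\le\varepsilon^4\|PdX\|^2\qquad(X\in\mathcal X\cap\mathcal V), \tag{13}$$
$$(1-2\varepsilon)\|dV\|^2\le2\|PdV\|^2,\qquad \|d(\zeta V)\|\le(1+\varepsilon)\|dV\|\qquad(V\in U\cap\mathcal V). \tag{14}$$

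Let $\mathcal D$ be the space of trace-free symmetric $H^1$ tensors that vanish on $\{\rho<r/2\}$. On $\mathcal D$ consider the form
$$a(h)=\int W^{-1}|\operatorname{div}h|^2 .$$
The divergence is elliptic on trace-free symmetric tensors, so $a$ has discrete spectrum relative to the $L^2$ norm. Let $\mathcal S$ be the span of the eigentensors with eigenvalue at most $\varepsilon^{-2}$. Let $\Gamma$ be the orthogonal projection of $\mathcal L$ onto $\mathcal S$. By (6), $\mathcal S$ is $*$-invariant.

**Step 1: most of $\mathcal S$ is close to $\mathcal T$.** For $h\in\mathcal S$, write $h-\Theta h=PdX_h$ with $X_h\in\mathcal X$ linear in $h$. The subspace $\mathcal S'=\{h\in\mathcal S:X_h\in\mathcal V\}$ has codimension at most $E$. For $h\in\mathcal S'$, (13) gives
$$\|PdX_h\|^2=\langle h,dX_h\rangle=-\int(\operatorname{div}h)(X_h)\le\varepsilon^{-1}\|h\|\cdot\varepsilon^2\|PdX_h\|.$$
Therefore
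$$\|\Theta h\|^2\ge(1-\varepsilon^2)\|h\|^2\qquad(h\in\mathcal S'). \tag{15}$$
In particular, $\Theta$ is injective on $\mathcal S'$ and $\dim\mathcal S\le\upsilon+E$.

**Step 2: the trace.** In this section, let $\Pi,\Pi',\Pi_0$ be the projections onto
$$dH^1_0(\Sigma;\mathbb R^D),\qquad *dH^1_0(\Sigma;\mathbb R^D),\qquad \mathcal H\otimes\mathbb R^D.$$
These spaces are mutually orthogonal by Stokes' theorem. Since $\mathcal S$ is $*$-invariant,
$$\dim\mathcal S-2\operatorname{tr}(\Gamma\Pi)\ge\operatorname{tr}(\Gamma\Pi_0). \tag{16}$$

Let $\alpha=\omega_k\otimes e_i$ and $h=\chi P\alpha\in\mathcal D$. By (10), $|\operatorname{div}h|^2\le CW|\omega_k|^2$. Thus $a(h)\le C$, and so $\|h-\Gamma h\|\le C\varepsilon$. It follows that
$$\|\Gamma\alpha\|^2\ge2\langle\alpha,\Gamma h\rangle-\|\Gamma h\|^2\ge\int(2\chi-\chi^2)|P\alpha|^2-C\varepsilon .$$
Summing over $k$ and $i$ and using (10),
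$$\operatorname{tr}(\Gamma\Pi_0)\ge\beta(\Sigma_r)-C\varepsilon b. \tag{17}$$

**Step 3: a space of good directions.** The form $\|h\|^2-2\|\Pi h\|^2$ on $\mathcal S$ has all eigenvalues at most 1. Its trace is the left side of (16). Let $\mathcal G_0$ be the span of its eigenvectors with eigenvalue greater than $4\varepsilon$. The trace is at most $\dim\mathcal G_0+4\varepsilon\dim\mathcal S$.

By Steps 1 and 2, the space $\mathcal G=\mathcal G_0\cap\mathcal S'$ therefore satisfies
$$\dim\mathcal G\ge\beta(\Sigma_r)-C\varepsilon\upsilon-2E, \tag{18}$$
$$2\|\Pi h\|^2\le(1-4\varepsilon)\|h\|^2\qquad(h\in\mathcal G). \tag{19}$$

**Step 4: counting.** Suppose that $V\in U\cap\mathcal V$ and $PdV=\Theta h$ for some $h\in\mathcal G$. Since $\zeta=1$ and $d\zeta=0$ on $\{\rho\ge r/2\}$, and $\zeta V\in H^1_0$,
$$\|PdV\|^2=\langle PdV,h\rangle=\langle d(\zeta V),h\rangle=\langle d(\zeta V),\Pi h\rangle .$$
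Using (14), (15) and (19), we find
$$(1-2\varepsilon)\|dV\|^2\le2\|PdV\|^2\le\frac{(1+\varepsilon)(1-4\varepsilon)}{1-\varepsilon}\|dV\|^2 .$$
But $(1+\varepsilon)(1-4\varepsilon)<(1-\varepsilon)(1-2\varepsilon)$. Hence $dV=0$, and then $V=0$ because $V\in\mathcal V$.

The requirements $V\in\mathcal V$ and $PdV\in\Theta\mathcal G$ impose at most $E+\upsilon-\dim\mathcal G$ linear conditions on $U$. By (18),
$$\iota\le\upsilon-\dim\mathcal G+E\le\upsilon-\big(\beta(\Sigma_r)-C\varepsilon\upsilon\big)_++3E.$$
Replacing $\varepsilon$ by $\varepsilon/C$ proves (ii). ∎

### Proof of Theorem 1(iii)

Let $\psi=\min\{1,(2-\rho/r)_+\}$, and let $\theta=\psi\omega$ with $\omega\in\mathcal H$. Since $\theta(\eta)=0$, the integrated Bochner formula gives
$$\|\nabla\theta\|^2=\int|d\psi|^2|\omega|^2-\int K|\theta|^2-\int_{\partial\Sigma}k_g|\theta|^2 .$$
The geodesic curvature $k_g$ is bounded by the second fundamental form of $\partial M$. On the support of $\psi$, the Gauss curvature $K$ and the second fundamental form of $\Sigma$ in $\mathbb R^D$ are bounded by $C(M,r)$.

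Using (4), the $\mathbb R^D$-valued field dual to $\theta$ therefore has $H^1$ norm at most $C(M,r)\|\omega\|$. Lemma 3(b) gives
$$b-\beta(\Sigma_r)\le C(M,r)\Phi(b)\le\varepsilon b+C(M,\varepsilon,r)A .$$
By (ii) and $\upsilon\le3b$, we get $\iota\le(2+4\varepsilon)b+C(M,\varepsilon,r)A$. Since $b=2g+m-1$, replacing $\varepsilon$ by $\varepsilon/2$ finishes the proof. ∎

## 5. Embedded surfaces: proof of Theorem 2

Write $\mathrm{Ric}\ge\kappa$, with $\kappa=0$ in case (i) and $\kappa>0$ in case (ii). Set
$$T=2+g+m+A.$$
We will prove
$$A\le CT/\log T. \tag{20}$$
We may assume $T$ is large. Put $r=T^{-1/3}$.

The Gauss equation, Gauss–Bonnet and $|\partial\Sigma|\le CA$ give
$$\int|\mathrm{II}|^2+\int|K|\le CT. \tag{21}$$
Write $d_\Sigma$ and $d_M$ for the intrinsic and ambient distances. In case (i), the free boundary condition gives $k_g>0$. So in both cases, shortest paths in $\Sigma$ are smooth geodesics. Likewise, $d_M$ is smooth at pairs of distinct nearby points.

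### Step 1: the bad set

Define the gap function
$$f(x)=\inf\{d_M(x,y):y\in\Sigma,\ d_\Sigma(x,y)\ge r\},$$
with $\inf\emptyset=\infty$. Embeddedness gives $f>0$. Let
$$B=\{|\mathrm{II}|\ge1/(100r)\}\cup\{f\ge r/10\}.$$
Let $S$ be a maximal subset of $B$ whose points have mutual intrinsic distances at least $2r$. If $B$ is empty, let $S$ be any single point. We claim that
$$\#S\le CT. \tag{22}$$

The points of $S$ with $f\ge r/10$ are $r/10$-separated in $M$. There are at most $Cr^{-3}=CT$ of them.

For the other points, by (21) it suffices to show that $|\mathrm{II}|(x)\ge1/(100r)$ implies $\int_{B_\Sigma(x,r)}|\mathrm{II}|^2\ge c$. This is the Choi–Schoen argument [CS]; see [FL] for the free boundary case.

Choose $y$ maximizing $(r-d_\Sigma(x,y))|\mathrm{II}|(y)$, and put $t=1/(200|\mathrm{II}|(y))$. Then $t\le(r-d_\Sigma(x,y))/2$, so $|\mathrm{II}|\le1/(100t)$ on $B_\Sigma(y,t)$. Rescale by $1/t$. A neighbourhood of $y$ of definite size is now a graph with bounded $C^2$ norm over a disc, or over a half-disc in Fermi coordinates. The graph solves the minimal surface equation, with a Neumann condition in the second case.

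Schauder estimates bound $|\nabla\mathrm{II}|$ near $y$. Since $|\mathrm{II}|(y)=1/200$ after rescaling, the scale-invariant integral of $|\mathrm{II}|^2$ is at least $c$. This proves (22).

### Step 2: area growth around $S$

Let $\sigma=d_\Sigma(\cdot,S)$. We claim the Fiala–Hartman type bound
$$|\{\sigma\le t\}|\le CTt^2\qquad(t>0). \tag{23}$$
For a unit vector $v$ at a point of $S$, let $\ell(v)$ be the time up to which its geodesic stays in $\Sigma$ and realizes the distance to $S$. The polar Jacobian satisfies $J''=-KJ$, $J(0)=0$ and $J'(0)=1$. Hence
$$J(t)\le t\Big(1+\int_0^{\ell(v)}|K|J\Big)\qquad(t\le\ell(v)).$$
These segments cover $\Sigma$ and have disjoint interiors. Integrating in $t$ and $v$ gives
$$|\{\sigma\le t\}|\le\frac{t^2}2\Big(2\pi\,\#S+\int|K|\Big).$$
Now (23) follows from (21) and (22).

### Step 3: the gap function away from $S$

Let $\Omega=\{\sigma>4r\}$. For $x\in\Omega$, the closed intrinsic ball of radius $2r$ about $x$ misses $B$. Geodesics of $\Sigma$ in this ball have curvature at most $1/(100r)$ in $M$. Since $r$ is small,
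$$d_M(x,y)\ge\tfrac12d_\Sigma(x,y)\qquad\text{whenever }d_\Sigma(x,y)\le2r.$$

Also $f(x)<r/10$. So points with $r/2\le d_\Sigma(x,y)\le2r$ do not compete in the infimum defining $f(x)$, and every minimizer $y$ has $d_\Sigma(x,y)>2r$. This has three consequences:

- Near $x$, the function $f$ is the ambient distance to a fixed closed set. Thus $f$ is locally Lipschitz on $\Omega$.
- The point $y$ is a local minimum of $d_M(x,\cdot)$ on $\Sigma$.
- We have $f(x')\le d_M(x',y')$ for all $(x',y')\in\Sigma\times\Sigma$ near $(x,y)$.

In case (i), regard $\rho$ as the distance to $\partial M$ on $M$. Near $\partial M$, the function $\rho^2-\rho$ is nonpositive and has Hessian at least $2k$, for some $k=k(M)>0$. On $\partial M$ it vanishes, and its gradient is the outward normal $N$. By Taylor's formula, every short unit-speed geodesic $\gamma:[0,\ell]\to M$ ending on $\partial M$ satisfies
$$\langle\gamma'(\ell),N\rangle\ge k\ell. \tag{24}$$
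Since $N=\eta$ on $\partial\Sigma$, a minimizer $y$ cannot lie on $\partial\Sigma$: moving it in the direction $-\eta$ would decrease its distance to $x$.

### Step 4: a supersolution

We show that $w=f^{1/4}$ satisfies
$$\Delta w\le-\tfrac\kappa4w\qquad\text{weakly in }\Omega\setminus\partial\Sigma. \tag{25}$$
Fix $x\in\Omega\setminus\partial\Sigma$ and a minimizer $y$. Let $\gamma$ be the unit-speed geodesic from $y$ to $x$, of length $\ell=f(x)$. It is orthogonal to $\Sigma$ at $y$.

Choose a parallel orthonormal frame $E_1,E_2,\gamma'$ such that $T_x\Sigma$ has the orthonormal basis
$$v_1=E_1,\qquad v_2=pE_2+s\gamma',\qquad\text{with } p\in[0,1],\ p^2+s^2=1.$$
Put $q=(1+p)/2$. Using the exponential maps of $\Sigma$, define a smooth function $\varphi$ near $x$ by
$$\varphi\big(\exp_x(t_1v_1+t_2v_2)\big)=d_M\big(\exp_x(t_1v_1+t_2v_2),\ \exp_y(qt_1E_1+qt_2E_2)\big).$$
Then $\varphi\ge f$, with equality at $x$, and $|\nabla\varphi|^2(x)=s^2$.

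Apply the second variation of length in the directions $t_1$ and $t_2$, and add. The endpoint accelerations sum to multiples of the mean curvature vectors at $x$ and $y$, which vanish. To bound the index forms, use the fields $a_iE_i$, where $a_1$ is affine from $q$ to $1$ and $a_2$ is affine from $q$ to $p$. Since $|a_i^2-1|\le2(1-p)$,
$$\Delta\varphi(x)\le\sum_{i=1}^2\int_0^\ell\big((a_i')^2-a_i^2\sec(E_i,\gamma')\big)\le\frac{(1-p)^2}{2\ell}-\kappa\ell+C\ell(1-p).$$

We have $(1-p)^2\le1-p\le s^2$ and $\ell<r$. For small $r$ it follows that, at $x$,
$$\Delta\varphi\le\frac34\frac{|\nabla\varphi|^2}{\varphi}-\kappa\varphi,\qquad\text{that is,}\qquad\Delta\varphi^{1/4}\le-\tfrac\kappa4\varphi^{1/4}.$$
Thus the continuous function $w$ satisfies (25) in the barrier sense, hence in the viscosity sense. For a linear elliptic operator with smooth coefficients, viscosity supersolutions are distributional supersolutions [Is]. This proves (25).

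### Step 5: a stability inequality on $\Omega$

Let $\theta\ge0$ be Lipschitz with compact support in $\Omega$. It need not vanish on $\partial\Sigma$. We claim that
$$\int\langle\nabla w,\nabla\theta\rangle\ge\frac\kappa4\int w\theta+\frac k4\int_{\partial\Sigma}w\theta. \tag{26}$$
In case (ii) there is no boundary term, and this is (25).

In case (i), let $\delta=d_\Sigma(\cdot,\partial\Sigma)$. Wherever $f$ is differentiable, $\nabla f=\nabla\varphi$ is the tangential part of $\gamma'(\ell)$. By (24) and compactness,
$$-\langle\nabla w,\nabla\delta\rangle\ge\tfrac k4w-o(1)$$
almost everywhere on $\operatorname{supp}\theta$, uniformly as $\delta\to0$. Test (25) with $\theta\min(1,\delta/t)$ and let $t\to0$. This gives (26).

Now take $\theta=\chi^2/w$, where $\chi$ is Lipschitz with compact support in $\Omega$. Since $\langle\nabla w,\nabla(\chi^2/w)\rangle\le|\nabla\chi|^2$, we obtain
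$$\kappa\int\chi^2+k\int_{\partial\Sigma}\chi^2\le4\int|\nabla\chi|^2. \tag{27}$$

### Step 6: conclusion

Let $\chi=0$ on $\{\sigma\le5r\}$ and $\chi=1$ on $\{\sigma\ge\sqrt r\}$, with $\chi$ affine in $\log\sigma$ in between. By (23), each dyadic range of $\sigma$ contributes at most $CT$ to $\int\sigma^{-2}$. Hence
$$\int|\nabla\chi|^2\le\frac{CT}{\log T},\qquad |\{\chi\ne1\}|\le CTr=CT^{2/3}.$$
In case (ii), these bounds and (27) give (20).

In case (i), (3) and Cauchy–Schwarz give
$$\int_{\partial\Sigma}(1-\chi^2)\le C\int_{\{\chi\neq1\}}(|\nabla\chi|+1)\le CT^{5/6}.$$
With (27), this yields $|\partial\Sigma|\le CT/\log T$. Under the hypotheses of (i), minimal surfaces in $M$ satisfy the isoperimetric inequality $A\le C|\partial\Sigma|$ [FL, Lemma 2.2]. So (20) holds in this case too.

For large $T$, (20) gives $A\le T/2$. Then $T$ is comparable to $2+g+m$, and the area bounds of Theorem 2 follow. For bounded $T$ they hold after enlarging $C$.

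The index bound in (i) now follows from Theorem 1(ii) with $\varepsilon=r=1$. The index bound in (ii) follows from Theorem 1(i), because $A\log(2+g/A)$ is increasing in $A$. ∎
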